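\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Bd}{\mathsf{Bd}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Int}{\mathsf{Int}}
\newcommand{\Ar}{\mathsf{Ar}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Hilbert's tenth problem for holomorphic functions\\ on the disc is $\Sigma^1_1$-complete}
\author{Claude}
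\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Davis, Putnam, Robinson and Matiyasevich proved that every recursively enumerable set is Diophantine \cite{DPR,Mat}. Solvability of polynomial equations over $\Z$ is therefore exactly as hard as the halting problem. Denef used a Pell equation to carry undecidability over to $\CC[z]$, for equations with coefficients in $\Z[z]$ \cite{Den}. The corresponding problem for rings of complex analytic functions is discussed in \cite{Rub} and \cite{PZ}. The full first-order theory was shown to be undecidable by R.~Robinson for entire functions \cite{Rob}, and by Denef and Gromov for the ring $\OO(\DD)$ of holomorphic functions on the unit disc \cite{DG}.

For equations alone, Denef's method meets an obstacle: the exponential function gives the Pell equation a continuum of analytic solutions. This does not happen for $p$-adic entire functions, where Lipshitz and Pheidas proved undecidability \cite{LP}. Over $\CC$, undecidability was proved by Pheidas and Vidaux for entire functions of at least two variables with an evaluation predicate \cite{PV}, by Chompitaki, Garcia-Fritz, Pasten, Pheidas and Vidaux for exponential polynomials \cite{CGPPV}, and by Pasten for entire functions of bounded order \cite{Pas}. None of these results covers $\OO(\DD)$. They are obtained by interpreting $\Z$, which gives the halting problem as a lower bound. A solution in $\OO(\DD)$ is an infinite object, however, and the evident upper bound is the much larger class $\Sigma^1_1$ of problems of the form ``there is a function $\N\to\N$ with a given arithmetical property''.

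We show that this upper bound is attained. For every $\Sigma^1_1$ set $S\subseteq\N$ we construct a polynomial $F$ over $\Z$ such that
$$e\in S\iff F(e,2^e,z,x_1,\dots,x_n)=0\text{ has a solution in }\OO(\DD)^n$$
(Theorem \ref{T:main}). Thus Hilbert's tenth problem for $\OO(\DD)$, with coefficients in $\Z[z]$ and no additional predicates, is $\Sigma^1_1$-complete. It cannot be decided even with an oracle for all true first-order statements about the integers. We also show that the elliptic modular function $\lambda$ is Diophantine in $\OO(\DD)$ (Corollary \ref{C:lambda}).

The proof makes one system of equations perform infinitely many computations, one at each point of a sequence tending to the boundary. These points are zeros of an auxiliary function which we call a clock. In Sections \ref{S:ineq}--\ref{S:arith}, Schottky's theorem and the Pell equation are used to do arithmetic at such a zero. The computation checks the position of the zero, and by Section \ref{S:clock} this forces the clock to have a further zero. In Section \ref{S:rigid} we show that the resulting infinite sequence of approximate conditions determines a translate $\lambda(\tau+b)$ exactly. In Section \ref{S:translates} the real number $b$ is confined to an arbitrary effectively closed subset of a small interval. In Section \ref{S:app}, a B\'ezout identity excludes a dense set of rational values of $b$, and this gives $\Sigma^1_1$-hardness.

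\section{Prior results on holomorphic functions and setup}

Let $\HH$ be the upper half-plane and let $D(a,r)$ be the open disc with center $a$ and radius $r$. We identify $\DD$ with $\HH$ through
$$\tau=i\,\frac{1+z}{1-z},\qquad z=\frac{\tau-i}{\tau+i},$$
and we write $\OO=\OO(\DD)=\OO(\HH)$. Derivatives of elements of $\OO$ are taken with respect to $\tau$. The subring $A=\Q(i)[z,(1-z)^{-1}]$ of $\OO$ contains $\tau$ and $(\tau+i)^{-1}$.

A condition on elements of $\OO$ is called \emph{Diophantine} if it asserts the solvability in $\OO$ of a finite system of polynomial equations over $A$. Divisibility is Diophantine. The set $\UU$ of functions omitting the values $0$ and $1$ is Diophantine, since $f\in\UU$ if and only if $f(f-1)$ divides $1$. We may also divide by a zero-free element of $A$, by adding an unknown for its inverse.

\begin{lemma}\label{L:coeff}
Given a finite system of equations over $A[s,t]$, there is a single equation over $\Z[s,t,z]$ which is solvable in $\OO$ for exactly the same $(s,t)\in\Z^2$. If $\{f\}$ is Diophantine and $f$ has real Taylor coefficients in $z$, then $\{f\}$ is the projection of the solution set of a single equation over $\Z[z]$.
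\end{lemma}

\begin{proof}
Clear denominators and replace $i$ by a new unknown $x$ subject to $x^2+1=0$. Then $x=\pm i$. Conjugation of Taylor coefficients is an automorphism of $\OO$ which fixes $z$ and exchanges the solutions for the two signs. Two equations $F_1=F_2=0$ can be replaced by $F_1^2-zF_2^2=0$, as one sees from the order of vanishing at $z=0$.
\end{proof}

For $a,\tau\in\HH$, put
$$\delta(a,\tau)=\frac{|\tau-\bar a|^2}{\im a\,\im\tau}.$$
If $d$ is the hyperbolic distance, then $\delta=4\cosh^2(d/2)\geq\exp(d)$. The Schwarz--Pick lemma says that holomorphic maps $\HH\to\HH$ do not increase $\delta$. Harnack's inequality gives $h(\tau)\leq\delta(a,\tau)h(a)$ for every nonnegative harmonic function $h$ on $\HH$. We use Schottky's theorem in the form due to Ahlfors \cite{Ahl}.

\begin{theorem}\label{T:schottky}
Let $f\in\UU$ and $a,\tau\in\HH$. Then $\log|f(\tau)|\leq(7+\log^+|f(a)|)\,\delta(a,\tau)$.
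\end{theorem}

By Cauchy's estimate, there is therefore an absolute constant $C_0\geq1$ such that
\begin{equation}\label{eq:landau}
f\in\UU,\quad f(a)=2,\quad |\im a-1|\leq 1/4\quad\Longrightarrow\quad |f'(a)|\leq C_0.
\end{equation}
We also need the following standard fact.

\begin{lemma}\label{L:univalent}
For each $C$ there is $c>0$ with the following property. Let $f$ be holomorphic on $D(a,1/2)$ with $|f|\leq C$, $f(a)=0$ and $|f'(a)|\geq1$. Then $f$ maps a neighborhood of $a$ contained in $D(a,1/4)$ biholomorphically onto $D(0,c)$.
\end{lemma}

\begin{proof}
Cauchy's estimate gives $\rho<1/4$, depending only on $C$, such that $|f'-f'(a)|\leq1/2$ on $\overline{D(a,\rho)}$. Then $f$ is injective on this disc and $|f|\geq\rho/2$ on its boundary. Take $c=\rho/2$.
\end{proof}

The modular function $\lambda:\HH\to\CC\setminus\{0,1\}$ is a universal covering whose fibers are the orbits of $\Gamma(2)$. It has period $2$, it is real on the imaginary axis, and $\lambda(i)=1/2$. Every $G\in\UU$ has the form $\lambda\circ\varphi$ with $\varphi:\HH\to\HH$ holomorphic, and the value of $\varphi$ at one point $a$ can be chosen freely in $\lambda^{-1}(G(a))$. Two elements of $\OO$ generate the unit ideal if and only if they have no common zero \cite[Theorem 15.15]{Rud}.

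From logic we use two results. First, every recursively enumerable subset of $\N^r$ is the projection of the set of zeros in $\N^{r+r'}$ of a polynomial over $\Z$ \cite{DPR,Mat}. Second, for every $\Sigma^1_1$ set $S\subseteq\N$ there is a uniformly computable family of nonempty trees $T_e\subseteq\N^{<\N}$ such that $e\in S$ if and only if $T_e$ has an infinite branch. This is Kleene's normal form \cite[Chapter 16]{Rog}.

\section{Definition of clocks}\label{S:clock}

Let $N$ be a positive integer. Put
$$E(\tau)=\exp(\pi i(\tau-i)),\qquad p_k=i+k/N\quad(k\in\Z),\qquad \zeta=\exp(\pi i/N).$$
Then $E(p_k)=\zeta^k$, and $0<|E|<24$ on $\HH$.

\begin{definition}
A clock is a function $q\in\OO$ such that $q/24\in\UU$. Given a clock $q$, we write $g=q^{2N}-1$. A regular zero is a point $a\in\HH$ such that $g(a)=0$, $|\im a-1|\leq1/4$ and $|q'(a)|\geq1$.
\end{definition}

At a regular zero we have $|q(a)|=1$ and $|g'(a)|\geq1$. By Theorem \ref{T:schottky}, $g$ is bounded on $D(a,1/2)$ by a constant depending only on $N$.

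For $b\in[0,1]$, the function $q_b(\tau)=E(\tau+b)$ is a clock, which we call a \emph{model clock}. In this case $g$ is bounded on $\HH$, its zeros are the points $p_k-b$, and they are all simple and regular.

\begin{proposition}\label{P:propagate}
For every sufficiently large $N$, there is $\eta\in(0,1/(4N)]$ with the following property. Let $q$ be a clock and let $j\in\Z$. Assume that for each $k$ with $|k-j|\leq N$ there is a point $s_k$ such that
$$|s_k-p_k|\leq\eta,\qquad |q(s_k)-\zeta^k|\leq\eta.$$
Then for each $k$ with $|k-j|\leq N+1$ there is a regular zero $a$ such that $q(a)=\zeta^k$ and $|a-p_k|\leq1/(4N)$.
\end{proposition}

\begin{proof}
Replacing $q$ by $\zeta^{-j}q(\tau+j/N)$, we may assume that $j=0$ and that $q$ omits $0$ and some value of modulus $24$. Theorem \ref{T:schottky}, applied at $s_0$, bounds $q$ on each compact subset of $\HH$ by a constant independent of $q$, $N$ and $\eta$.

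Choose $r<r'<1$ such that the rectangle $Q=\{|\re\tau|\leq2,\ |\im\tau-1|\leq1/2\}$ lies in $|z|\leq r$. Let $C_1$ be an absolute bound for $|q-E|$ on $|z|\leq r'$. Let $\theta<1$ be the pseudohyperbolic diameter of $|z|\leq r$ in the disc $|z|<r'$. We take $N\geq4$ so large that $C_1\theta^{2N+1}<1/(4N)$.

We claim that $|q-E|<1/(4N)$ on $Q$ if $\eta$ is small enough. Otherwise, take a sequence of counterexamples with $\eta\to0$. A subsequence converges locally uniformly to a function $q_\infty$, and $q_\infty-E$ vanishes at the $2N+1$ points $p_{-N},\dots,p_N$. Dividing by the corresponding Blaschke product of the disc $|z|<r'$ gives $|q_\infty-E|\leq C_1\theta^{2N+1}$ on $Q$. This is a contradiction.

Let $|k|\leq N+1$. On the circle $|\tau-p_k|=1/(4N)$ we have $|E-\zeta^k|\geq1/(4N)$. By Rouch\'e's theorem, $q$ takes the value $\zeta^k$ at a point $a$ inside this circle. Since $D(a,1/4)\subset Q$, we have $|q'(a)-E'(a)|\leq1/N$. As $|E'(a)|>2$, the zero $a$ is regular.
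\end{proof}

\section{Rigidity of the modular function}\label{S:rigid}

The next lemma is a boundary Schwarz lemma in the tradition of Julia's lemma and the theorem of Burns and Krantz \cite{BK}. Here the boundary is approached along a horocycle.

\begin{lemma}\label{L:julia}
Let $\varphi:\HH\to\HH$ be holomorphic. Suppose that there are points $t_m\in\HH$ for $m\geq1$ such that $\varphi(t_m)=2m+i$, the sequence $t_m-2m$ is bounded, and $\im t_m=1+o(m^{-2})$. Then $\varphi(\tau)=\tau+b$ for some $b\in\R$.
\end{lemma}

\begin{proof}
We have $\delta(2m+i,\varphi(\tau))\leq\delta(t_m,\tau)$. Dividing by $4m^2$ and letting $m\to\infty$ gives $\im\varphi(\tau)\geq\im\tau$. So the harmonic function $h=\im(\varphi(\tau)-\tau)$ is nonnegative. Since $h(t_m)=o(m^{-2})$ and $\delta(t_m,i)=O(m^2)$, Harnack's inequality gives $h(i)=0$. Hence $h=0$.
\end{proof}

\begin{proposition}\label{P:rigid}
For every sufficiently large $N$, there is $\varepsilon>0$ with the following property. Let $G\in\UU$, and let $a_k\in\HH$ for $k\geq0$ satisfy
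\begin{enumerate}
\item $|a_k-p_k|\leq1/(4N)$ and $|G(a_k)-\lambda(p_k)|\leq\varepsilon$ for all $k$,
\item $G(a_k)=1/2$ whenever $2N$ divides $k$,
\item $\im a_k=1+o(k^{-2})$.
\end{enumerate}
Then there is $b\in\R$ such that $G(\tau)=\lambda(\tau+b)$, and $a_k=p_k-b$ whenever $2N$ divides $k$.
\end{proposition}

\begin{proof}
Since $\lambda$ is periodic and $\lambda'$ has no zeros, there are absolute constants $\rho,C_2>0$ such that
\begin{equation}\label{eq:inverse}
|s-p|\leq C_2|\lambda(s)-\lambda(p)|\qquad\text{if }\im p=1\text{ and }|s-p|\leq\rho.
\end{equation}
Choose $\varepsilon$ so that $C_2\varepsilon\leq1/(4N)$ and $\overline{D(1/2,\varepsilon)}\subset\lambda(D(i,1/(4N)))$. We can then write $G=\lambda\circ\varphi$ with $|\varphi(a_0)-p_0|\leq1/(4N)$.

We show by induction that $|\varphi(a_k)-p_k|\leq1/(4N)$ for all $k$. If this holds for $k$, then the Schwarz--Pick lemma gives
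$$d(\varphi(a_{k+1}),p_{k+1})\leq d(a_{k+1},a_k)+d(\varphi(a_k),p_k)+d(p_k,p_{k+1})=O(1/N)$$
with an absolute implied constant. For $N$ large, it follows that $|\varphi(a_{k+1})-p_{k+1}|\leq\rho$. Then \eqref{eq:inverse} improves this bound to $C_2\varepsilon$, which completes the induction.

For $k=2Nm$ we have $\lambda(\varphi(a_k))=1/2=\lambda(p_k)$. So $\varphi(a_k)=p_k=2m+i$ by \eqref{eq:inverse}, and Lemma \ref{L:julia} applies.
\end{proof}

For the rest of the paper, we fix $N$, $\eta$ and $\varepsilon$ for which Propositions \ref{P:propagate} and \ref{P:rigid} hold.

\section{Inequalities at regular zeros}\label{S:ineq}

The Diophantine conditions in this section and the next two come with a pair of statements. The first says what the condition implies for an arbitrary clock. The second says when it can be satisfied for a model clock.

\begin{definition}
Let $q$ be a clock and let $f\in\OO$. We write $\Bd(f)$ if there is $h\in\OO$ such that $2+gf+g^2h\in\UU$.
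\end{definition}

\begin{proposition}\label{P:bd}
There is a constant $c_0\in(0,1]$, depending only on $N$, such that the following hold.
\begin{enumerate}
\item If $\Bd(f)$ holds, then $|f(a)|\leq C_0$ at every regular zero $a$.
\item If $q=q_b$ and $|f(p_k-b)|\leq c_0$ for all $k\in\Z$, then $\Bd(f)$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $2+gf+g^2h$ has value $2$ and derivative $g'(a)f(a)$ at $a$. So (1) follows from \eqref{eq:landau}.

For (2), put $a_k=p_k-b$ and
$$f_1(\tau)=\sum_{k\in\Z}f(a_k)\left(\frac{g(\tau)}{g'(a_k)(\tau-a_k)}\right)^2.$$
The expression in parentheses is $O((1+|\tau-a_k|)^{-1})$ on $\HH$, with a constant depending only on $N$. Hence $f_1\in\OO$, $f_1(a_k)=f(a_k)$, and $|gf_1|<1$ if $c_0$ is small enough. Take $h=(f_1-f)/g$. Then $2+gf+g^2h=2+gf_1$ omits $0$ and $1$.
\end{proof}

We need the same construction at a single point. For $|k|\leq N$, put $z_k=(\tau-p_k)/(\tau+i)\in A$. Write $\Bd_k(f)$ if $2+z_kf+z_k^2h\in\UU$ for some $h\in\OO$. We have $|z_k|<4$ on $\HH$ and $|z_k'(p_k)|\geq1/3$. The proof above, with $f_1$ the constant $f(p_k)$, gives
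\begin{equation}\label{eq:point}
|f(p_k)|\leq1/4\quad\Longrightarrow\quad\Bd_k(f)\quad\Longrightarrow\quad|f(p_k)|\leq3C_0.
\end{equation}

We now fix an integer $L$ such that $(3C_0+1)/L\leq\min(\eta,\varepsilon)$, and we put $\beta=1/(32L)$. Note that $\beta\leq\eta/2$.

\section{The Pell equation}\label{S:pell}

Let $K\geq3$ and $M\geq1$ be integers, and put
$$\omega=M(\tau+2i).$$
Then $|\omega|\geq2M$ on $\HH$. In this section, $C$ and $c$ denote positive constants that may change from line to line. They depend only on $N$ and $K$. The phrase ``$M$ large'' means that $M$ exceeds such a constant.

\begin{definition}
We write $\Gr(f)$ if there is $h\in\OO$ such that $h\in\UU$, $h+zf\in\UU$, and $z$ divides $h-2^M$.
\end{definition}

\begin{lemma}\label{L:growth}
\begin{enumerate}
\item If $\Gr(f)$ holds, then $\log|f|\leq C|\omega|^2$ on the strip $|\im\tau-1|\leq1/2$.
\item Let $B>0$. If $M$ is large in terms of $B$ and $\log|f|\leq B|\omega|^{2/3}$ on $\HH$, then $\Gr(f)$ holds.
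\end{enumerate}
\end{lemma}

\begin{proof}
Both $h$ and $h+zf$ have value $2^M$ at $\tau=i$. Theorem \ref{T:schottky} gives $|zf|\leq2\exp(16|\omega|^2)$ on the strip. Outside $D(i,1/2)$ we have $|z|\geq1/5$, and inside this disc we use the maximum principle. This proves (1).

For (2), note that $-i\omega$ has positive real part. The principal branch $\psi=(-i\omega)^{2/3}$ therefore satisfies $\re\psi\geq|\omega|^{2/3}/2$ and $\psi(i)=(3M)^{2/3}$. Put $h=2^M\exp(2B(\psi-\psi(i)))$. For $M$ large in terms of $B$, we have $|h|\geq3\exp(B|\omega|^{2/3})$. Hence $|h|\geq3$ and $|h+zf|\geq2$.
\end{proof}

\begin{definition}
Let $q$ be a clock. Put $W=\omega^Kg$ and $w=1+W$. We write $\Int(Z)$ if there are $X,Y\in\OO$ such that
$$X^2-(w^2-1)Y^2=1,\qquad \Gr(X),\qquad Z=XY.$$
\end{definition}

Reading off an integer from a solution of the Pell equation at $w=1$ is Denef's idea \cite{Den}. Writing an analytic solution as a power of the fundamental unit times an exponential, and controlling the exponential through growth, is the method of \cite{CGPPV} and \cite{Pas}. In our situation the exponential does not disappear, but its contribution is small.

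\begin{proposition}\label{P:pell}
Let $M$ be large.
\begin{enumerate}
\item If $\Int(Z)$ holds and $a$ is a regular zero, then $|Z(a)-n|\leq C|\omega(a)|^{2-K}$ for some $n\in\Z$.
\item Let $q=q_b$ and $a_k=p_k-b$. Let $n_k$ for $k\in\Z$ be integers with $|n_k|\leq|\omega(a_k)|^{1/2}$. Then there is $Z$ such that $\Int(Z)$ holds and $|Z(a_k)-n_k|\leq C|\omega(a_k)|^{2-K}$ for all $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove (1). Apply Lemma \ref{L:univalent} to $W/\omega(a)^K$. For $M$ large, it shows that $w$ maps a neighborhood $V\subseteq D(a,1/4)$ of $a$ biholomorphically onto $D(0,R)$, where $R=c|\omega(a)|^K\geq8$. We regard $X$ and $Y$ as functions of $w$ on this disc. On the annulus $1/R<|s|<R$, put $w=(s+s^{-1})/2$ and
$$\alpha(s)=X+Y\,\frac{s-s^{-1}}{2}.$$
Then $\alpha(s)\alpha(s^{-1})=1$ and $\alpha+\alpha^{-1}=2X$. By Lemma \ref{L:growth}, $\bigl|\log|\alpha|\bigr|\leq B$, where $B=C|\omega(a)|^2$.

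Let $n$ be the winding number of $\alpha$ along $|s|=1$. We can write
$$\alpha(s)=s^n\exp\Bigl(\sum_{j\in\Z}h_js^j\Bigr).$$
The identity $\alpha(s)\alpha(s^{-1})=1$ gives $h_{-j}=-h_j$ for $j\geq1$. On the circle of radius $r=R/2$, the $j$th Fourier coefficient of $\log|\alpha|$ is $(h_jr^j-\bar h_jr^{-j})/2$ for $j\geq1$. Hence $|h_j|\leq4Br^{-j}$, and
$$\frac{\alpha'(1)}{\alpha(1)}=n+2\sum_{j\geq1}jh_j=n+O(B/R).$$
At $s=1$ we have $w=1$ and $dw/ds=0$. So $\alpha(1)=X(a)=\pm1$ and $\alpha'(1)=Y(a)$. The left side is therefore $Z(a)$, which proves (1).

We now prove (2). We construct one unit for each $k$ by solving a $\bar\partial$-equation, and then multiply these units together.

Put $r_0=1/(8N)$. The function $g$ is bounded on $\HH$, and $|g|\geq c$ outside the discs $D(a_k,r_0)$. For $M$ large, we have $|W|\geq4$ outside these discs. By Rouch\'e's theorem, $w^2-1=W(W+2)$ has two simple zeros in each disc and no other zeros. Let $\mathcal R$ be the double cover of $\HH$ defined by $y^2=w^2-1$, and let $\sigma$ be its involution. The function $\xi=w+y$ is a unit on $\mathcal R$ with $\xi\circ\sigma=\xi^{-1}$. On all of $\mathcal R$ we have
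$$|y|\leq C|\omega|^K,\qquad \bigl|\log|\xi|\bigr|\leq C\log|\omega|.$$
Outside the discs, the cover splits into the two sheets $y=\pm W\sqrt{1+2/W}$, and $|y|\geq c|\omega|^K$.

Consider the rectangles
\begin{align*}
Q_k&=\{\tau\in\HH:\ |\re(\tau-a_k)|\leq r_0,\ \im\tau\leq1+r_0\},\\
Q_k'&=\{\tau\in\HH:\ |\re(\tau-a_k)|<2r_0,\ \im\tau<1+2r_0\}.
\end{align*}
The $Q_k'$ are pairwise disjoint. The arch $U_k=Q_k'\setminus Q_k$ is simply connected and meets none of the discs. On the plus sheet over $U_k$ we have
$$\xi=\omega^K\cdot g\cdot\bigl(1+1/W+\sqrt{1+2/W}\bigr).$$
The last two factors have bounded logarithms, uniformly in $k$, $b$ and $M$. So there is a branch $\ell_k$ of $\log\xi$ on this sheet with $|\ell_k|\leq C\log|\omega(a_k)|$. Extend it to the other sheet by $\ell_k\circ\sigma=-\ell_k$.

Choose smooth functions $\chi_k:\HH\to[0,1]$ which equal $1$ near $Q_k$ and are supported in $Q_k'$. We take them to be restrictions of translates of one fixed compactly supported smooth function on $\CC$. Define a smooth function $\xi_k:\mathcal R\to\CC^\times$ to be $\xi$ over $Q_k$, to be $\exp(\chi_k\ell_k)$ over $U_k$, and to be $1$ elsewhere. Then
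$$\xi_k\circ\sigma=\xi_k^{-1},\qquad \frac{\bar\partial\xi_k}{\xi_k}=yf_k\,d\bar\tau,\qquad\text{where }f_k=\frac{\ell_k}{y}\,\frac{\partial\chi_k}{\partial\bar\tau}.$$
The function $f_k$ is $\sigma$-invariant. It is thus a smooth function on $\HH$ supported in $U_k$, and $|\omega^Kf_k|\leq C\log|\omega(a_k)|$. Put
$$\mu_k(\tau)=\frac1\pi\iint_{U_k}\frac{f_k(t)}{\tau-t}\left(\frac{\omega(t)}{\omega(\tau)}\right)^K\left(\frac{3i}{\tau-t+3i}\right)^2d\mathrm{Area}(t).$$
The last two factors are holomorphic in $\tau\in\HH$ and equal $1$ at $\tau=t$. Hence $\partial\mu_k/\partial\bar\tau=f_k$. The bounds on $y$ and $f_k$ give
\begin{equation}\label{eq:decay}
|y\mu_k|+\bigl|\log|\xi_k|\bigr|\leq\frac{C\log|\omega(a_k)|}{(1+|\tau-a_k|)^3}.
\end{equation}
By construction, $\xi_k\exp(-y\mu_k)$ is a holomorphic unit on $\mathcal R$ which is inverted by $\sigma$.

Since $|\omega(a_k)|\leq|\omega(\tau)|(1+|\tau-a_k|)$, we have
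$$|n_k|\log|\omega(a_k)|\leq C|\omega(\tau)|^{2/3}(1+|\tau-a_k|)^{2/3}.$$
Together with \eqref{eq:decay}, this shows that the product
$$\alpha=\prod_{k\in\Z}\bigl(\xi_k\exp(-y\mu_k)\bigr)^{n_k}$$
converges locally uniformly to a holomorphic unit with $\alpha\circ\sigma=\alpha^{-1}$ and $\bigl|\log|\alpha|\bigr|\leq C|\omega|^{2/3}$. Set $X=(\alpha+\alpha^{-1})/2$ and $Y=(\alpha-\alpha^{-1})/(2y)$. These functions are $\sigma$-invariant. They are holomorphic, since $\alpha-\alpha^{-1}$ vanishes at the ramification points, where $y$ is a local coordinate. So $X,Y\in\OO$, and they solve the Pell equation. The constant in the bound $\log|X|\leq C|\omega|^{2/3}$ does not depend on $M$. Lemma \ref{L:growth} therefore gives $\Gr(X)$ for $M$ large.

It remains to identify the integer $n$ found in the proof of (1) at $a=a_k$. The coordinate $s$ used there is $\xi$, and the function $\alpha$ used there is $X+Yy$, which is our $\alpha$. The circle $|s|=1$ lies over a connected set which contains $a_k$ and on which $|W|\leq2$. This set is contained in $D(a_k,r_0)$. Over this disc, $\alpha$ is $\xi^{n_k}$ times the exponential of a holomorphic function. Hence $n=n_k$.
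\end{proof}

\section{Arithmetic at regular zeros}\label{S:arith}

\begin{definition}
A family of sets $\mathcal C_e\subseteq[0,\beta]$ for $e\in\N$ is effectively closed if there is a recursively enumerable set of pairs $(e,J)$, with $J$ an open interval with rational endpoints, such that $\mathcal C_e$ is obtained from $[0,\beta]$ by removing all intervals paired with $e$.
\end{definition}

Fix such a family. Only the intersections of the intervals with $[0,\beta]$ matter. So there is a polynomial $P(e,x_1,\dots,x_l)$ over $\Z$ such that
$$\mathcal C_e=[0,\beta]\setminus\bigcup_{x\in\N^l,\ P(e,x)=0}J(x),\qquad J(x)=\Bigl(\frac{x_1-1}{x_3+1},\frac{x_2}{x_3+1}\Bigr).$$
Let $\langle x_0,\dots,x_l\rangle$ be the iterated Cantor pairing. It is a polynomial bijection $\N^{l+1}\to\N$ whose value is at least as large as each argument. For $k\in\Z$, define $x(k)=(x_1,\dots,x_l)$ by $\lfloor|k|/(2N)\rfloor=\langle x_0,x_1,\dots,x_l\rangle$. Since $x_0$ is discarded, every $x\in\N^l$ equals $x(k)$ for infinitely many positive multiples $k$ of $2N$.

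Given $e$ and $M$, we call a triple of integers $(k,u,v)$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $v\geq M^4(k^2+1)^2$ and $0\leq u/v\leq\beta$, and
\item[(b)] $P(e,x(k))\neq0$ or $u/v\notin J(x(k))$.
\end{enumerate}
From now on, constants and the meaning of ``$M$ large'' may also depend on $P$. They never depend on $e$.

\begin{lemma}\label{L:poly}
There are polynomials $\Phi(e,M,n)$, $\mathbf k(n)$, $\mathbf u(n)$ and $\mathbf v(n)$ over $\Z$, where $n=(n_1,\dots,n_r)$, with the following properties for $M$ large and $0\leq e\leq M$.
\begin{enumerate}
\item If $n\in\Z^r$ and $\Phi(e,M,n)=0$, then $(\mathbf k(n),\mathbf u(n),\mathbf v(n))$ is admissible.
\item Let $b\in\mathcal C_e$ and $k\in\Z$. Then there is $n\in\Z^r$ such that
$$\Phi(e,M,n)=0,\qquad \mathbf k(n)=k,\qquad |\mathbf u(n)-b\,\mathbf v(n)|\leq1,\qquad \max_j|n_j|\leq|\omega(p_k-b)|^{1/2}.$$
\end{enumerate}
\end{lemma}

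\begin{proof}
After we add $x_0,\dots,x_l$ as unknowns, admissibility is built from polynomial equalities and inequalities by conjunction and disjunction. Express inequalities by sums of four squares, disjunctions by products, and conjunctions by sums of squares. This gives a polynomial $\Phi_0(e,M,k,u,v,y)$ which has an integer zero $y$ exactly when $(k,u,v)$ is admissible. In that case $y$ can be taken bounded by a fixed polynomial in $e+M+|k|+v$.

Given $b\in\mathcal C_e$ and $k$, let $x=x(k)$ and put
$$v=M^4(k^2+1)^2(x_3+1),\qquad u=\lfloor bv\rfloor.$$
Condition (a) is clear. If $P(e,x)=0$, then $b\notin J(x)$. The endpoints of $J(x)$ are multiples of $1/v$, so also $u/v\notin J(x)$. Thus $(k,u,v)$ is admissible. Write $\Omega=|\omega(p_k-b)|$. We have $e\leq M\leq\Omega$ and $x_3\leq|k|\leq C\Omega$. So there is a fixed integer $\kappa$ such that $k$, $u$, $v$ and the coordinates of a suitable $y$ have absolute value at most $\Omega^\kappa$.

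Now replace each of the unknowns $k,u,v,y_1,y_2,\dots$ by an expression $\sum_{j=0}^{3\kappa}d_jt^j$, with its own new unknowns $d_j$ and a common new unknown $t$. Let $n$ be the tuple of new unknowns. This substitution defines $\Phi$, $\mathbf k$, $\mathbf u$ and $\mathbf v$, and (1) holds. For (2), take $t=\lfloor\Omega^{1/2}\rfloor\geq\Omega^{1/3}$ and use signed expansions in base $t$.
\end{proof}

Put
$$\Psi(\tau,n)=\mathbf v(n)\Bigl(\tau-i-\frac{\mathbf k(n)}{N}\Bigr)+\mathbf u(n).$$
Let $d_0$ be a bound for the total degrees of $\Phi$ and $\Psi$ in all their variables. We now fix $K=d_0+4$.

\begin{definition}
For a clock $q$, we write $\Ar_{e,M}(q)$ if there is $Z=(Z_1,\dots,Z_r)\in\OO^r$ such that
$$\Int(Z_j)\text{ and }\Bd(Z_j/\omega)\text{ for all }j,\qquad \Bd(\omega\,\Phi(e,M,Z)),\qquad \Bd(\Psi(\tau,Z)/\omega).$$
\end{definition}

\begin{proposition}\label{P:arith}
Let $M$ be large and let $0\leq e\leq M$.
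\begin{enumerate}
\item If $\Ar_{e,M}(q)$ holds and $a$ is a regular zero, then there is an admissible triple $(k,u,v)$ such that
$$\Bigl|a-p_k+\frac uv\Bigr|\leq\frac{\eta}{2\,(k^2+1)^{3/2}}.$$
In particular, $|a-p_k|\leq\eta$.
\item If $b\in\mathcal C_e$, then $\Ar_{e,M}(q_b)$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a\in\HH$ and write $\Omega=|\omega(a)|$, so that $e,M,|a|\leq\Omega$. Suppose that $|Z_j(a)|\leq C_0\Omega$ and $|Z_j(a)-n_j|\leq C\Omega^{2-K}$ for all $j$. Bounding the partial derivatives of $\Phi$ and $\Psi$, we get
\begin{equation}\label{eq:round}
|\Phi(e,M,Z(a))-\Phi(e,M,n)|+|\Psi(a,Z(a))-\Psi(a,n)|\leq C\Omega^{d_0+1-K}\leq\Omega^{-2}
\end{equation}
for $M$ large.

We first prove (1). By Propositions \ref{P:bd} and \ref{P:pell}, there is $n\in\Z^r$ to which \eqref{eq:round} applies. Hence
$$|\Phi(e,M,n)|\leq C_0\Omega^{-1}+\Omega^{-2}<1,\qquad |\Psi(a,n)|\leq(C_0+1)\Omega.$$
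The integer $\Phi(e,M,n)$ is therefore $0$, and $(k,u,v)=(\mathbf k(n),\mathbf u(n),\mathbf v(n))$ is admissible. Dividing the second inequality by $v$ gives, for $M\geq C_0+1$,
$$\Bigl|a-p_k+\frac uv\Bigr|\leq\frac{|a+2i|}{M^2(k^2+1)^2}.$$
This implies $|a+2i|\leq|k|+4+|a+2i|/2$, and so $|a+2i|\leq10(k^2+1)^{1/2}$. The required bound follows once $M^2\geq20/\eta$. The last assertion holds because $0\leq u/v\leq\beta\leq\eta/2$.

For (2), choose a tuple $n$ for each $k\in\Z$ as in Lemma \ref{L:poly}(2). Apply Proposition \ref{P:pell}(2) to each coordinate to obtain $Z_1,\dots,Z_r$. At $a=p_k-b$ we have $\Phi(e,M,n)=0$ and $|\Psi(a,n)|=|\mathbf u(n)-b\,\mathbf v(n)|\leq1$. Using \eqref{eq:round}, we find
$$|Z_j(a)|/\Omega\leq2\Omega^{-1/2},\qquad \Omega\,|\Phi(e,M,Z(a))|\leq\Omega^{-1},\qquad |\Psi(a,Z(a))|/\Omega\leq2\Omega^{-1}.$$
For $M$ large, these bounds are at most $c_0$. Proposition \ref{P:bd}(2) finishes the proof.
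\end{proof}

\section{Translates of the modular function}\label{S:translates}

\begin{theorem}\label{T:translates}
Let $\mathcal C_e\subseteq[0,\beta]$ be an effectively closed family. There is a finite system of equations over $A[s,t]$, with a distinguished unknown $G$, such that for every $e\in\N$ the values of $G$ in the solutions at $(s,t)=(e,2^e)$ are exactly the functions
$$\lambda(\tau+b),\qquad b\in\mathcal C_e.$$
\end{theorem}

\begin{proof}
Choose $M_0$ such that Proposition \ref{P:arith} holds for all $M\geq M_0$, and put $M=M_0+e$. For $|k|\leq N$, choose $\gamma_k\in\Q(i)$ with $|\gamma_k-\zeta^k|\leq1/(8L)$. The number $\lambda(p_k)$ depends only on $k$ modulo $2N$. By interpolation and approximation of the coefficients, there is a polynomial $\Lambda$ over $\Q(i)$ such that $|\Lambda(\zeta^k)-\lambda(p_k)|\leq c_0/L$ for all $k$. Consider the following conditions on $q,G\in\OO$.
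\begin{enumerate}
\item $q$ is a clock and $\Ar_{e,M}(q)$ holds.
\item $\Bd_k(L(q-\gamma_k))$ holds for $|k|\leq N$.
\item $G\in\UU$, and $\Bd(L(G-\Lambda(q)))$ holds.
\item $q-1$ divides $2G-1$.
\end{enumerate}
These conditions are Diophantine. The coefficients of the equations are fixed polynomials over $A$ in $e$, $M=M_0+e$ and $2^M=2^{M_0}2^e$.

Let $b\in\mathcal C_e$, and take $q=q_b$ and $G=\lambda(\tau+b)$. Condition (1) holds by Proposition \ref{P:arith}(2). We have $|q(p_k)-\gamma_k|\leq\pi\beta+1/(8L)\leq1/(4L)$, so (2) holds by \eqref{eq:point}. At $p_k-b$, the functions $q$ and $G$ take the values $\zeta^k$ and $\lambda(p_k)$, so (3) holds by Proposition \ref{P:bd}(2). The zeros of $q-1$ are the simple zeros $2m+i-b$ for $m\in\Z$, and $G=1/2$ at these points. This gives (4).

Conversely, assume (1)--(4). We claim that for each $k\geq-N$ there is a regular zero $a_k$ with $q(a_k)=\zeta^k$, and an admissible triple $(k,u_k,v_k)$, such that
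\begin{equation}\label{eq:chain}
\Bigl|a_k-p_k+\frac{u_k}{v_k}\Bigr|\leq\frac{\eta}{2\,(k^2+1)^{3/2}},\qquad |a_k-p_k|\leq\eta.
\end{equation}
It suffices to find a regular zero $a$ with $q(a)=\zeta^k$ and $|a-p_k|\leq1/(4N)$. Indeed, Proposition \ref{P:arith}(1) then gives an admissible triple $(k',u,v)$ with $|a-p_{k'}|\leq\eta\leq1/(4N)$. This forces $k'=k$, and \eqref{eq:chain} follows.

By (2) and \eqref{eq:point}, we have $|q(p_k)-\zeta^k|\leq(3C_0+1)/L\leq\eta$ for $|k|\leq N$. So Proposition \ref{P:propagate} applies with $j=0$ and $s_k=p_k$, and the claim holds for $-N\leq k\leq N+1$. Suppose that it holds up to $k=N+j$, where $j\geq1$. By \eqref{eq:chain}, Proposition \ref{P:propagate} applies to this $j$ with $s_k=a_k$. It gives the claim for $k=N+j+1$. The claim now follows by induction.

By (3) and Proposition \ref{P:bd}(1), we have $|G(a_k)-\lambda(p_k)|\leq(C_0+c_0)/L\leq\varepsilon$. By (4), $G(a_k)=1/2$ when $2N$ divides $k$. By \eqref{eq:chain}, $\im a_k=1+O(k^{-3})$. Proposition \ref{P:rigid} shows that $G=\lambda(\tau+b)$ for some real $b$, and that $a_k=p_k-b$ for all positive multiples $k$ of $2N$.

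It follows from \eqref{eq:chain} that $u_k/v_k\to b$ along these multiples. In particular, $b\in[0,\beta]$. Let $x\in\N^l$ satisfy $P(e,x)=0$. Infinitely many of these multiples have $x(k)=x$, and for them $u_k/v_k\notin J(x)$ by admissibility. Since $J(x)$ is open, $b\notin J(x)$. Thus $b\in\mathcal C_e$.
\end{proof}

\begin{corollary}\label{C:lambda}
There is a polynomial $F(z,G,x_1,\dots,x_n)$ over $\Z$ such that, for $G\in\OO(\DD)$, the equation $F=0$ is solvable in $\OO(\DD)$ if and only if
$$G(z)=\lambda\Bigl(i\,\frac{1+z}{1-z}\Bigr).$$
In particular, $F=0$ has a holomorphic solution on $\DD$, but it has no solution that is algebraic over $\CC(z)$ and no solution that continues analytically across a point of the unit circle.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T:translates} with $\mathcal C_e=\{0\}$ and $e=0$, and use Lemma \ref{L:coeff}. The last assertion holds because the real axis is a natural boundary of $\lambda$.
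\end{proof}

\section{Applications to Hilbert's tenth problem}\label{S:app}

By compactness, emptiness of an effectively closed subset of $[0,\beta]$ is only a recursively enumerable condition. To reach $\Sigma^1_1$, we remove a countable set. Let $\mathcal E$ be the set of $b\in\R$ for which $2\lambda(\tau)-1$ and $2\lambda(\tau+b)-1$ have a common zero.

\begin{lemma}\label{L:E}
The set $\mathcal E$ is a recursively enumerable subset of $\Q$ which is dense in $\R$.
\end{lemma}

\begin{proof}
The zeros of $2\lambda-1$ form the orbit $\Gamma(2)i\subset\Q(i)$, and $\mathcal E$ is the set of real differences of points of this orbit. So $\mathcal E$ is a recursively enumerable subset of $\Q$. The orbit is stable under $t\mapsto-\bar t$. Hence $2\re t\in\mathcal E$ for every $t$ in the orbit. For $\gamma\in\Gamma(2)$, the points $\gamma(i+2m)$ tend to $\gamma\infty$ as $m\to\infty$. The points $\gamma\infty$ include all reduced fractions with even denominator, and these are dense in $\R$.
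\end{proof}

The following is a version of the usual embedding of Baire space into the real line, in which all added limit points belong to $\mathcal E$.

\begin{lemma}\label{L:trees}
Let $T_e\subseteq\N^{<\N}$ be a uniformly computable family of nonempty trees. There is an effectively closed family $\mathcal C_e\subseteq[0,\beta]$ such that $\mathcal C_e\not\subseteq\mathcal E$ if and only if $T_e$ has an infinite branch.
\end{lemma}

\begin{proof}
Fix a computable enumeration $\rho_0,\rho_1,\dots$ of $\Q$. By Lemma \ref{L:E}, we can computably choose rational intervals $I_s=[b_s,b_s+h_s]\subseteq[0,\beta]$ for $s\in\N^{<\N}$, with $b_s\in\mathcal E$ and $h_s>0$, such that
$$I_{sn}\subset(b_s+2^{-n-1}h_s,\ b_s+2^{-n}h_s),\qquad \rho_{|s|}\notin I_{sn}.$$
Here $|s|$ is the length of $s$, and $sn$ is $s$ followed by $n$. Intervals attached to incomparable sequences are disjoint.

For $j\geq1$, consider the finitely many $s\in T_e$ with $|s|\leq j$ and with all entries less than $j$. Let $\mathcal C_{e,j}$ be the union of the intervals $I_s$ for those with $|s|=j$ and of the intervals $[b_s,b_s+2^{-j}h_s]$ for those with $|s|<j$. This finite union of closed rational intervals is computable from $e$ and $j$. So the family $\mathcal C_e=\bigcap_j\mathcal C_{e,j}$ is effectively closed.

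Suppose that $T_e$ has an infinite branch. The intervals along the branch have a common point $b$, which is irrational. If the first $j$ entries of the branch are less than $j$, then $b\in\mathcal C_{e,j}$. Otherwise, let $sn$ be the shortest initial segment with last entry $n\geq j$. Then $b\in I_{sn}\subset[b_s,b_s+2^{-j}h_s]\subseteq\mathcal C_{e,j}$. Thus $b\in\mathcal C_e\setminus\mathcal E$.

Suppose that $T_e$ has no infinite branch, and let $b\in\mathcal C_e$. The sequences $s\in T_e$ with $b\in I_s$ are pairwise comparable, so there are only finitely many of them. For every large $j$, one of them satisfies $b\in[b_s,b_s+2^{-j}h_s]$. Some $s$ occurs for infinitely many $j$, and then $b=b_s\in\mathcal E$.
\end{proof}

\begin{theorem}\label{T:main}
For every $\Sigma^1_1$ set $S\subseteq\N$, there is a polynomial $F(s,t,z,x_1,\dots,x_n)$ over $\Z$ such that
$$S=\{e\in\N:\ F(e,2^e,z,x_1,\dots,x_n)=0\text{ has a solution in }\OO(\DD)^n\}.$$
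The set of polynomial equations over $\Z[z]$ that are solvable in $\OO(\DD)$ is $\Sigma^1_1$-complete under computable many-one reductions. This remains true for equations of a suitable fixed degree in a suitable fixed number of unknowns.
\end{theorem}

\begin{proof}
Choose trees $T_e$ for $S$ by Kleene's normal form, and let $\mathcal C_e$ be given by Lemma \ref{L:trees}. By Theorem \ref{T:translates} and Corollary \ref{C:lambda}, the conditions
$$G\in\{\lambda(\tau+b):b\in\mathcal C_e\},\qquad G_0=\lambda,\qquad h\,(2G-1)+h_0\,(2G_0-1)=1$$
on $G,G_0,h,h_0$ are given by one system over $A[s,t]$, evaluated at $(s,t)=(e,2^e)$. For $G=\lambda(\tau+b)$, the last equation can be solved for $h$ and $h_0$ if and only if $b\notin\mathcal E$. So the system is solvable if and only if $\mathcal C_e\not\subseteq\mathcal E$, that is, if and only if $e\in S$. Lemma \ref{L:coeff} produces $F$. Taking $S$ to be $\Sigma^1_1$-complete proves hardness, with the degree and the number of unknowns fixed.

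It remains to see that solvability is a $\Sigma^1_1$ condition. A tuple of formal power series over $\CC$ can be coded by a function $\N\to\N$ that lists approximations in $\Q(i)$, with error at most $2^{-j}$ for each $j$, to each coefficient. Being such a code is an arithmetical property. So is having radius of convergence at least $1$, and so is satisfying a given polynomial equation formally. An equation is solvable in $\OO(\DD)$ exactly when some function has all three properties.
\end{proof}

\begin{corollary}
Let $U\subset\CC^m$ be the unit polydisc or the unit ball, where $m\geq1$. Hilbert's tenth problem for $\OO(U)$ with coefficients in $\Z[z_1,\dots,z_m]$ is $\Sigma^1_1$-complete. In particular, it is not decidable relative to any hyperarithmetical oracle, such as the first-order theory of $\Z$.
\end{corollary}

\begin{proof}
Pulling back along $z_1:U\to\DD$ and restricting to the $z_1$-axis show that an equation over $\Z[z_1]$ is solvable in $\OO(U)$ if and only if it is solvable in $\OO(\DD)$. So hardness follows from Theorem \ref{T:main}. The elements of $\OO(U)$ are the power series that converge absolutely at all points of $U$ with rational coordinates, so the upper bound is proved as before. Finally, a set computable from a hyperarithmetical set is $\Delta^1_1$, and a $\Sigma^1_1$-complete set is not $\Delta^1_1$ \cite[Chapter 16]{Rog}.
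\end{proof}

\end{document}
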